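# Refined Ooguri–Vafa integrality for all links

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Labastida–Mariño–Ooguri–Vafa (LMOV) integrality holds for HOMFLYPT *homology*, before taking Euler characteristics. The result covers every framed link and all colors, and defines integer refined BPS invariants. The framed LMOV theorem is a specialization of it. We also construct, for every knot and every partition, a finite-dimensional colored homology with row–column mirror symmetry.

## 1. Introduction

### Previous results

Ooguri and Vafa [OV] made two predictions about the generating series of the colored HOMFLYPT invariants of a link. The first is that it counts holomorphic curves, which is the theorem of Ekholm and Shende [ES]. The second, sharpened in [LMV], is that it is the multiple cover series of finitely many integers in each degree. Liu and Peng [LP] proved this for zero framing, and Liu, Peng and Zhu [LPZ] recently proved it for all framings.

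These integers were predicted to be indices of spaces of BPS states, and Gukov, Schwarz and Vafa [GSV] proposed that link homology is such a space. Integrality should then hold for the Poincaré series of colored link homology. Refined statements of this kind were proposed and tested in [GKS, KN]. For symmetric colors they follow whenever the superpolynomials have a quiver formula [KRSS]. To my knowledge, none has been proved for arbitrary knots, even for symmetric colors.

Colored homology is also expected to have a mirror symmetry $\lambda\leftrightarrow\lambda'$ and to grow exponentially [GS, GGS]. The symmetry is known in the uncolored case [GHM], and for rows and columns on positive torus knots [Co]. Exponential lower bounds are known for one-column colors [We].

### Notation

We work over $\mathbb C$ with triply graded spaces. A vector of *weight* $q^ia^hu^k$ has Hochschild degree $h$ and cohomological degree $k$. It contributes $(-1)^{h+k}q^ia^hu^k$ to the character $\operatorname{ch}$. No cancellation occurs, so $\operatorname{ch}$ is the full Poincaré series. Setting $u=1$ gives the Euler characteristic. Put
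$$t=u^2/q,\qquad M=(1-q)(1-t),\qquad z=q^{1/2}-q^{-1/2},\qquad \mathcal L=\mathbb Z[q^{\pm1},a^{\pm1},u^{\pm1}].$$
The involution $q\leftrightarrow t$ fixes $a$ and $u$.

We write $\operatorname{Exp}f=\exp\sum_d\psi_d(f)/d$, where $\psi_d$ raises every variable to the $d$-th power. Its inverse is $\operatorname{Log}$. Square brackets denote plethystic substitution, so $p_k[-X]=-p_k[X]$.

Let $L$ be an oriented link with components $\alpha=1,\dots,\ell$ and framings $\tau_\alpha$. For a tuple of partitions $\boldsymbol\lambda$, let $P_{\boldsymbol\lambda}(L)$ be the framed HOMFLYPT invariant of $L$ decorated by the skein elements $W_{\lambda_\alpha}$ of [ES]. Our conventions are that $L_+-L_-=zL_0$, a positive curl is $a^{1/2}$, and the unknot is $(a^{1/2}-a^{-1/2})/z$.

Let $L^{\mathbf n}$ be the cable with $n_\alpha$ parallel copies of component $\alpha$. Put $S_{\mathbf n}=\prod S_{n_\alpha}$ and $s_{\boldsymbol\lambda}=\prod s_{\lambda_\alpha}[X_\alpha]$. A graded representation $H$ of $S_{\mathbf n}$ has Frobenius character
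$$\operatorname{Fr}H=\sum_{\boldsymbol\lambda}\operatorname{ch}(H_{\boldsymbol\lambda})\,s_{\boldsymbol\lambda},$$
where $H_{\boldsymbol\lambda}$ is the multiplicity space of the irreducible representation $\boldsymbol\lambda$.

Write $\mathcal H^0$ for triply graded Khovanov–Rozansky homology and $\mathcal H$ for its $y$-ification [GH], normalized as in (3.2).

### Results

**Theorem A.** *The group $S_{\mathbf n}$ acts on $\mathcal H(L^{\mathbf n})$ and on $\mathcal H^0(L^{\mathbf n})$, and these representations are invariants of the framed link $L$. Define*
$$Z_L=\sum_{\mathbf n}\operatorname{Fr}\mathcal H(L^{\mathbf n}),\qquad Z^0_L=\sum_{\mathbf n}\operatorname{Fr}\mathcal H^0(L^{\mathbf n}).$$
*Then*
$$Z_L\big|_{u=1}=\sum_{\boldsymbol\lambda}(-1)^{\sum\tau_\alpha|\lambda_\alpha|}P_{\boldsymbol\lambda}(L)\prod_\alpha s_{\lambda_\alpha}\!\left[\frac{(-1)^{\tau_\alpha}a^{(1-\tau_\alpha)/2}X_\alpha}{z}\right].\tag{1.1}$$

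Thus $Z_L$ refines the curve count of [ES]. The main result is the following.

**Theorem B (refined integrality).** *For every framed link there are integers $\mathsf N_{\boldsymbol\lambda,g,i,j}$, finitely many of them nonzero for each $\boldsymbol\lambda$, such that*
$$Z_L=\operatorname{Exp}\Big(\sum_{\boldsymbol\lambda\ne\emptyset}\ \sum_{g\ge0}\ \sum_{i,j\in\mathbb Z}\mathsf N_{\boldsymbol\lambda,g,i,j}\,\big((1-q)(1-t)\big)^{g-1}a^iu^j\,s_{\boldsymbol\lambda}\Big).$$
*Moreover, every Schur coefficient of $(1-q)\operatorname{Log}Z^0_L$ lies in $\mathcal L$.*

At $u=1$ we have $M=-z^2$. The substitutions $X\mapsto\pm a^{k/2}X$ commute with $\operatorname{Exp}$ and preserve integrality. So (1.1) and Theorem B imply the framed LMOV theorem, which we do not use.

For a zero-framed knot $K$, Proposition 4 identifies $H_n(K)=\mathcal H^0(K^n)^{S_n}$ with the standard $n$-colored HOMFLYPT homology [WW, HRW], up to a grading shift. Taking $X$ to be one variable gives
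$$\sum_{n\geq0}\operatorname{ch}H_n(K)\,X^n=\prod_{n\ge1}\ \prod_{i,j,k}\ \prod_{m\ge0}(1-q^{i+m}a^ju^kX^n)^{-\mathsf D_{n,i,j,k}},$$
with finitely many nonzero integers $\mathsf D_{n,i,j,k}$ for each $n$.

**Theorem C.** *For every knot $K$ and partition $\lambda$ there is a finite-dimensional, quadruply graded invariant $\mathbf H_\lambda(K)$. Let $\mathcal P_\lambda\in\mathcal L$ be its character, counted with signs in the fourth grading, and give $K$ framing zero. Then:*

1. *$\mathcal P_\lambda|_{u=1}=\prod_{\square\in\lambda}(1-aq^{c(\square)})\cdot P_\lambda(K)/P_\lambda(\bigcirc)$, where $c$ is the content.*
2. *There is an isomorphism $\mathbf H_\lambda(K)\cong\mathbf H_{\lambda'}(K)$ exchanging $q$ and $t$.*
3. *$\dim\mathbf H_\lambda(K)\ge(\dim\mathbf H_\square(K))^{|\lambda|}$.*
4. *At $q=1$ we have $\mathcal P_\lambda=\prod_j\mathcal P_{(1^{\lambda'_j})}$. In particular $\mathcal P_{(n)}=\mathcal P_\square^{\,n}$ there.*

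Theorem B has the shape predicted in [KN]. That paper uses the refined Chern–Simons invariants of torus knots and also conjectures positivity. We do not prove positivity, nor that $\mathcal P_\lambda$ equals those invariants. We also do not compare $\mathbf H_\lambda$ with homologies defined by projectors.

### Method

The homology $\mathcal H(K^n)$ is a coherent sheaf on $(\mathbb C^2)^n$. We make it $S_n$-equivariant and show that it factorizes where the $x$-coordinates separate. This removes every denominator $1-q^k$ from the logarithm, except a single $1-q$. An equivariant form of the hard Lefschetz theorem of [GHM] then does the same for $t$.

Deducing integrality from factorization is an idea of Kontsevich–Soibelman [KS] and Okounkov [Ok]. Symmetric group actions on undeformed homology of cables, and their relation to colors, were studied by Gorsky and Wedrich [GW], following Grigsby, Licata and Wehrli. The $y$-ified action for nonnegatively framed unknots is in [GH]. The definition of $\mathbf H_\lambda$ is motivated by [GNR].

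## 2. Curved Rouquier complexes and traces

Every construction with variables $y$ has an ordinary version, obtained by setting $y=0$.

### 2.1 Background

Let $R=\mathbb C[x_1,\dots,x_N]$. The $x_i$ have weight $q$ and the $y_i$ have weight $t$. Primes denote right actions. For $w\in S_N$, let $R_w$ and $\mathbb C[y]_w$ be the rank one bimodules with $x_i'=x_{w(i)}$ and $y'_i=y_{w(i)}$.

A *curved complex* is a graded bimodule $C\otimes\mathbb C[y]_w$, with $C$ a bounded graded $R$-bimodule, together with an endomorphism $\Delta$ of weight $u$ such that
$$\Delta^2=\sum x_iy_i-\sum x'_iy'_i .$$
Juxtaposition means tensor product over $R[y]$. The symbol $\operatorname{Hom}$ means closed weight-preserving maps modulo homotopy.

Let $B_i=R\otimes_{R^{s_i}}R$, $\bar x=x_i-x_{i+1}$ and $\bar y=y_i-y_{i+1}$. Let $\mathsf m:B_i\to R$ be multiplication, and define $\mathsf m^*:R\to B_i$ by $1\mapsto x_i-x'_{i+1}$. With $\mathbb C[y]_{s_i}$ understood, set
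$$F(\sigma_i)=(q^{-1}B_i\oplus q^{-1}uR,\ \mathsf m+\bar y\,\mathsf m^*),\qquad F(\sigma_i^{-1})=(qu^{-1}R\oplus B_i,\ \mathsf m^*+\bar y\,\mathsf m).$$
Tensor products define $F(b)$ for a braid word $b$. Its differential is $d+\sum y_i\xi_i$. The $\xi_i$ anticommute and square to zero, and $[d,\xi_i]=x_i-x'_{w^{-1}(i)}$.

Apply Hochschild homology to $C$ term by term, giving $dx_i$ weight $a$, and impose $y_i=y_i'$. The result is a complex $CY$, whose homology is $HY$. The ordinary version is $HHH$. For bimodules flat on both sides there is a natural *rotation* isomorphism $CY(EF)\cong CY(FE)$.

We use the following known facts.

**(R1)** The complexes $F(b)$ satisfy the braid group relations up to homotopy equivalence. The homology $HY(b)$ is a finitely generated module over $\mathbb C[x_c,y_c]$, where $c$ runs over the components of the closure. For a knot, $HY$ and $HHH$ are nonzero and free over $\mathbb C[x,y]$ and $\mathbb C[x]$ respectively [GH].

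**(R2)** Partial Hochschild homology in the last strand takes values in complexes over the derived category of bimodules. At $y=0$ it sends the last crossing to a shift of the identity bimodule, up to homotopy [Ho, Proposition 3.10]. In our gradings the shift is $\eta=au/q$ for a positive crossing and $1$ for a negative one.

**(R3)** Identify a crossing in the Hecke algebra with $q^{\pm1/2}[F(\sigma^{\pm1})]$. If $b$ has writhe $e(b)$, then [Kh]
$$\operatorname{ch}HHH(b)|_{u=1}=(a/q)^{N/2}q^{-e(b)/2}\langle b\rangle ,$$
where $\langle b\rangle$ is the framed HOMFLYPT invariant of the closure. This extends linearly to the Hecke algebra.

**(R4)** A braid colored by positive integers has an invertible Rickard complex of singular Soergel bimodules. Its $HHH$ is the standard colored homology. Up to shift and homotopy, split and merge bimodules slide through crossings and absorb crossings between their legs [HRW, §2].

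At $y=0$, the homology of $F(\sigma_i^{\pm1})$ is $R_{s_i}$. It is generated by $x_i-x_i'\in B_i$ for the positive crossing and by $1\in B_i$ for the negative one. Hence $F(b)|_{y=0}$ has homology $R_w$, with a preferred generator of weight $1$.

**Lemma 1.** *Let $\delta\in R$ be nonzero and homogeneous. A class in $\operatorname{Hom}(F(b),R[\delta^{-1}]\otimes_RF(b))$ is determined by its effect on the preferred generator. Every closed endomorphism of $F(b)$ of negative cohomological degree is null-homotopic.*

*Proof.* Since $F(b)$ is invertible, the homotopy classes of all weights are the left multiplications by $R[\delta^{-1}][y]$. Each $y_i$ has cohomological degree $2$. ∎

So two words for one braid are related by a unique generator-preserving equivalence, up to homotopy. We call it $\mathrm{can}$. These maps are closed under composition and tensor product.

### 2.2 Traces

Let $E$ be finitely generated and free on both sides, with dual $E^\vee$. A closed map $c:EF\to F'E$ has a trace
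$$\operatorname{tr}(E,c):HY(F)\to HY(E^\vee EF)\xrightarrow{c}HY(E^\vee F'E)\cong HY(F'EE^\vee)\to HY(F').$$
At $y=0$ we allow $F$ and $F'$ to live over different polynomial rings. We need three properties.

**(T1)** The trace is linear in $c$ and depends only on the homotopy type of $(E,c)$.

**(T2)** A composite of traces is the trace of the tensor product.

**(T3)** Suppose $E=\bigoplus E_k$ as a graded bimodule. Then the chain map defining the trace is the sum of the corresponding expressions for the diagonal blocks $E_kF\to F'E_k$.

The first two are standard [PS]. The third holds because evaluation and coevaluation are diagonal.

For braids $g$ and $b$, put
$$\rho(g)=\operatorname{tr}(F(g),\mathrm{can}):HY(b)\to HY(gbg^{-1}).$$
Then $\rho(g')\rho(g)=\rho(g'g)$. Taking $F(g^{-1})$ as the dual shows that $\rho(g)$ is a composite of canonical maps and one rotation. It permutes the $x_c$ and $y_c$ as $g$ permutes the components.

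## 3. The symmetric group action

Present $L$ by a framed braid $\beta$, that is, a braid with integer twists on its strands. Suppose component $\alpha$ has $m_\alpha$ strands, self-writhe $e_\alpha$ and total twist $f_\alpha$. Then $\tau_\alpha=e_\alpha+f_\alpha$.

Let $b$ be the cabled braid. Each strand of type $\alpha$ becomes a block of $n_\alpha$ strands, and each twist becomes a full twist. Map $\prod\mathrm{Br}_{n_\alpha}$ to $\mathrm{Br}_N$ by placing the same braid on all blocks of one type. The image commutes with $b$, so it acts on $HY(b)$ through $\rho$.

**Proposition 2.** *This action factors through $S_{\mathbf n}$. The same holds for $HHH(b)$.*

*Proof.* A standard generator maps to a product $g=\sigma_{(1)}\cdots\sigma_{(m)}$ of Artin generators on disjoint pairs of strands. Number them so that $\sigma_{(j)}b=b\,\sigma_{(j+1)}$, with indices modulo $m$. Write $F=F(b)$. We show that $\rho(g)=\rho(g^{-1})$ by computing one trace in two ways.

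*Step 1: cyclic traces.* Let $E_j$ be curved complexes on these pairs of strands, with closed maps $c_j:E_jF\to FE_{j+1}$. Composing and reordering gives a map $E_1\cdots E_mF\to FE_1\cdots E_m$. Call its trace $T(E_\bullet)$. It is multilinear in the $c_j$ and homotopy invariant.

Let $\theta$ be an odd symbol of weight $q/u$. Suppose $E_j=E_j^0\oplus\theta E^1_j$ as graded bimodules, and that $c_j$ carries $E^0_jF$ into $FE^0_{j+1}$. Then, at chain level,
$$T(E_\bullet)=T(E^0_\bullet)-T(E^1_\bullet).\tag{3.1}$$
Indeed, by (T3) the summand indexed by $\epsilon\in\{0,1\}^m$ contributes only if $\epsilon_{j+1}\le\epsilon_j$ for all $j$ modulo $m$. So $\epsilon$ is constant. The sign is the supertrace of a cyclic permutation on $\theta^{\otimes m}$, which is $(-1)^m(-1)^{m-1}=-1$.

*Step 2: a cone.* Let $\psi:qF(\sigma_i)\to F(\sigma_i^{-1})$ be the identity on $B_i$ and multiplication by $\bar y$ on $R$. A weight-preserving map between these complexes is a scalar on $B_i$ and a linear form in $y$ on $R$. It is closed exactly when it is a multiple of $\psi$. On preferred generators, $\psi$ is multiplication by $\bar x$.

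Since $F$ is invertible, the maps $\psi_{(j)}\otimes1_F$ and $1_F\otimes\psi_{(j+1)}$ lie, after applying $\mathrm{can}$, in the same one-dimensional Hom space. They agree on preferred generators, so they are homotopic.

Put $E_j=\operatorname{Cone}(\psi_{(j)})=F(\sigma_{(j)}^{-1})\oplus\theta F(\sigma_{(j)})$. A homotopy gives a triangular map $c_j$ with diagonal entries $\mathrm{can}$. By (3.1),
$$T(E_\bullet)=\rho(g^{-1})-\rho(g).$$

*Step 3: a smaller model.* Cancelling the two copies of $B_i$ shows that $E_j$ is homotopy equivalent to
$$K_j=\big(R\otimes\mathbb C[y]_{s_i}\otimes\Lambda[\theta],\ \bar x\,\partial_\theta+\bar y\,\theta\big),\qquad\text{where }\sigma_i=\sigma_{(j)}.$$
A weight-preserving endomorphism of $K_j$ is diagonal with scalar entries. If it is closed, the two entries agree.

The complexes $K_jF$ and $FK_{j+1}$ have the same underlying bimodule. Put $\xi=\xi_i-\xi_{i+1}$ and $\bar x'=x'_{w^{-1}(i)}-x'_{w^{-1}(i+1)}$. In the left $y$-variables, their differentials are
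$$\Delta_F-\bar y\xi+\bar x\partial_\theta+\bar y\theta\qquad\text{and}\qquad\Delta_F+\bar x'\partial_\theta+\bar y\theta .$$
Conjugation by $\tilde c_j=1+\xi\partial_\theta$ fixes $\xi$ and $\partial_\theta$. It sends $\theta$ to $\theta+\xi$, and $\Delta_F$ to $\Delta_F-(\bar x-\bar x')\partial_\theta$. So $\tilde c_j$ is an isomorphism $K_jF\to FK_{j+1}$. As $F$ is invertible, $\tilde c_j$ spans this Hom space, and $c_j$ corresponds to a scalar multiple of it.

The map $\tilde c_j$ is triangular with two identical diagonal blocks. By (3.1), $T(K_\bullet)=0$. Hence $T(E_\bullet)=0$.

Setting $y=0$ in these maps and homotopies proves the statement for $HHH$. ∎

### Normalization

Put $d_\alpha=(e_\alpha+m_\alpha-1)/2$, which is an integer. Let $D$ be the line spanned by the rational function
$$\prod_{c<c'}(x_c-x_{c'})^{\operatorname{lk}(c,c')},$$
where $c,c'$ are components of $L^{\mathbf n}$. It has weight $q^\Lambda$, where $\Lambda=\sum_{c<c'}\operatorname{lk}(c,c')$. The group $S_{\mathbf n}$ acts on it by $\prod_\alpha\operatorname{sgn}^{\tau_\alpha}$. Define
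$$\mathcal H(L^{\mathbf n})=\eta^{-\sum n_\alpha d_\alpha}\,HY(b)\otimes D,\qquad\mathcal H^0(L^{\mathbf n})=\eta^{-\sum n_\alpha d_\alpha}\,HHH(b)\otimes D.\tag{3.2}$$

## 4. Factorization

A *typed set* is a finite set $I$ with a map to $\{1,\dots,\ell\}$. Put $A_I=\mathbb C[x_i,y_i:i\in I]$ and $\delta_{J,J'}=\prod_{i\in J,\,j\in J'}(x_i-x_j)$.

A *factorization system* consists of finitely generated graded $A_I$-modules $V_I$, functorial in type-preserving bijections and with $V_\emptyset=\mathbb C$, together with weight-preserving module isomorphisms
$$(V_J\otimes V_{J'})[\delta_{J,J'}^{-1}]\cong V_{J\sqcup J'}[\delta_{J,J'}^{-1}].$$
These must be functorial, associative and commutative. Commutativity uses the Koszul sign rule for each of the degrees $h$ and $k$.

By Proposition 2, the homologies of the cables define functors of typed sets. One orders the elements of each type, and identifies different orderings by $\rho$.

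**Proposition 3.** *The modules $HY(b)\otimes D$ form a factorization system. So do the modules $HHH(b)\otimes D$.*

*Proof.* First take any braid word $b$ with a partition of its strands into classes $J$. Let $b_J$ be the word formed by the strands in $J$. Let $\delta$ be the product of the $x_i-x_j$ over pairs of left endpoints in different classes. Put
$$\Theta(b)=\big(\boxtimes_JF(b_J)\big)[\delta^{-1}],$$
with the variables at each end matched by position within each class. Since $\delta$ is symmetric within each class, it acts on $\Theta(b)$ as the corresponding product at the right end, up to sign. Thus $\Theta(bb')=\Theta(b)\Theta(b')$.

We define $\phi:F(b)\to\Theta(b)$ crossing by crossing. At a crossing within one class, $\phi$ is localization. At a crossing between two classes, $\Theta$ is $R_{s_i}[\delta^{-1}]$ with zero differential. There $\phi$ is zero on $R$. On $B_i$ it is the quotient map to $R_{s_i}$, divided by $\bar x$ if the crossing is positive. This map is closed because it kills the image of $\mathsf m^*$. It preserves weights and preferred generators.

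We have $B_i[\bar x^{-1}]=R[\bar x^{-1}]\oplus R_{s_i}[\bar x^{-1}]$ and $\mathsf m\mathsf m^*=\bar x$. So after localization, $\phi$ at a mixed crossing is a projection with contractible kernel. By induction on the length of $b$, the map $\phi$ induces a homotopy equivalence $R[\delta^{-1}]\otimes_RF(b)\simeq\Theta(b)$.

The map $\phi$ has three compatibilities.

- It is transitive under refinement of the partition, as one sees at each crossing.
- It intertwines $\mathrm{can}$ with $\boxtimes_J\mathrm{can}$. Both composites preserve preferred generators, so Lemma 1 applies.
- It commutes with rotation, because $\phi_{bb'}=\phi_b\otimes\phi_{b'}$ and rotation is natural.

Now suppose each class is a union of components of the closure. Hochschild homology and rotation are compatible with localization and with the Künneth isomorphism. We obtain isomorphisms
$$HY(b)[\delta^{-1}]\cong\Big(\bigotimes_JHY(b_J)\Big)[\delta^{-1}]$$
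that are transitive and intertwine $\rho(g)$ with $\bigotimes_J\rho(g_J)$. They use no ordering of the classes. On homology, inverting $\delta$ means inverting $x_c-x_{c'}$ for components in different classes.

If $b$ is a cable of $\beta$, so is each $b_J$. Let $g$ be the generator exchanging two adjacent parallel components. If they lie in one class $J$, then $g_J$ is the corresponding generator and the other $g_{J'}$ are trivial. If they lie in different classes, every $g_J$ is trivial. This proves functoriality, so the $HY(b)$ form a factorization system.

Finally, the fractional ideals generated by $D_{J\sqcup J'}$ and by $D_JD_{J'}$ coincide after inverting $\delta_{J,J'}$. So tensoring with $D$ preserves the structure. Everything specializes to $y=0$. ∎

## 5. Comparison with colored homology

In this section $y=0$ and $F=F(b)$, where $b$ is a cable with permutation $w$.

Let $S_\mu\subset S_{\mathbf n}$ be a Young subgroup. Let $G\subset S_N$ be the product of the corresponding Young subgroups of all the blocks. Conjugation by $w$ permutes the simple reflections of $G$, and its fixed subgroup is the diagonal copy of $S_\mu$.

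Let $Y$ and $Y^*$ denote $R$ as an $(R,R^G)$-bimodule and as an $(R^G,R)$-bimodule. Let $C$ be the Rickard complex of the cable of $\beta$ whose parallel strands are colored by the parts of $\mu$. By (R4), after shifting $C$ there are equivalences
$$c:YC\to FY,\qquad c^*:Y^*F\to CY^*.$$
The same shift works for both, since in each case it places the generator of the homology of $C$ in weight $1$.

**Proposition 4.** *We have $HHH(C)\cong HHH(b)^{S_\mu}$. Moreover,*
$$\operatorname{ch}HHH(b)_{\boldsymbol\lambda}\big|_{u=1}=(a/q)^{N/2}\,q^{-e(b)/2}\,a^{-\sum f_\alpha n_\alpha/2}\,P_{\boldsymbol\lambda}(L).\tag{5.1}$$

*Proof.* Put
$$\iota=\operatorname{tr}(Y,c):HHH(C)\to HHH(b),\qquad\jmath=\operatorname{tr}(Y^*,c^*):HHH(b)\to HHH(C).$$
Let $V=R/R^G_+R$, so that $Y^*Y\cong V\otimes R^G$.

*Step 1: the Euler characteristic of $C$.* Rotation gives
$$HHH(FYY^*)\cong HHH(Y^*YC)=V\otimes HHH(C).$$
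The class of $YY^*$ in the Hecke algebra is $(\operatorname{ch}V)\,\mathbf e$, where $\mathbf e$ is the $q$-symmetrizer of $G$. So the Euler characteristic of $HHH(C)$ is given by (R3) with $\langle b\,\mathbf e\rangle$ in place of $\langle b\rangle$.

The symmetrizers slide along the cable and are idempotent. Their closures in the annulus are the $W_{(k)}$, and the $W_\lambda$ multiply as Schur functions [Lu]. Hence this Euler characteristic is the sum of the right sides of (5.1), weighted by the Kostka numbers $K_{\boldsymbol\lambda\mu}$.

At $a=q$, the invariant $P_{\boldsymbol\lambda}$ is the $\mathfrak{gl}_1$ invariant. It is nonzero exactly when every $\lambda_\alpha$ has at most one row. In particular $HHH(C)\neq0$.

*Step 2: $\rho(g)\iota=\iota$ for each generator $g$ of $S_\mu$.* By (R4), $F(g)Y\simeq Y$. By (T1) and (T2), $\rho(g)\iota$ is therefore the trace of another map $YC\to FY$. This map agrees with $c$ on homology, because $\mathrm{can}$ preserves generators. Since $\operatorname{Hom}(YC,FY)\cong\operatorname{End}(Y)=\mathbb C$, it is homotopic to $c$.

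*Step 3: $\jmath\iota$ is a nonzero scalar.* It is the trace of the equivalence
$$Y^*YC\to Y^*FY\to CY^*Y.$$
As $C$ is invertible, this equivalence is an invertible matrix over $R^G$, indexed by a homogeneous basis of $V$. The diagonal entries are scalars. By (T3), $\jmath\iota$ is the ordinary trace of the matrix $\bar c\in GL(V)$ obtained by reducing modulo $R^G_+$.

For $f\in R$, left multiplication by $w(f)$ on $F$ is homotopic to right multiplication by $f$. Also $c$ is left $R$-linear and $c^*$ is right $R$-linear. Therefore $\bar c(w(f)v)=f\,\bar c(v)$, so $\bar c$ is a nonzero multiple of $w^{-1}$.

Now $V$ is a tensor product of coinvariant algebras, one for each block. The permutation $w$ moves these factors cyclically along each component of $L$. Its trace on $V$ is thus $|S_\mu|\ne0$.

*Step 4: $\iota\jmath\in\rho(\mathbb CS_\mu)$.* Let $\mathcal T$ be the span of all traces $\operatorname{tr}(E,\gamma)$, where $E$ is a bounded complex of Soergel bimodules for $G$ and $\gamma\in\operatorname{Hom}(EF,FE)$. It contains $\iota\jmath$ and $\rho(S_\mu)$. We claim that $\dim\mathcal T\le|S_\mu|$.

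Let $B_p$, for $p\in G$, be the self-dual indecomposable Soergel bimodules. By Soergel's theorem, $\operatorname{Hom}(B_p,B_{p'})$ is $\mathbb C$ if $p=p'$ and zero otherwise [EW]. By (R4), $FB_sF^{-1}\simeq B_{wsw^{-1}}$ for simple reflections $s\in G$. Conjugation by $F$ is a monoidal autoequivalence. Induction on length and the Krull–Schmidt property then give $FB_pF^{-1}\simeq B_{wpw^{-1}}$ for all $p$.

Let $E'\subset E$ be the term of highest cohomological degree and let $E''=E/E'$. Conjugation by $F$ preserves the Soergel bimodules for $G$ in each cohomological degree, so $\operatorname{Hom}(E'F,FE'')=0$. After a homotopy, $\gamma$ is therefore triangular.

By (T3) and induction, $\mathcal T$ is spanned by traces with $E=B_p$; shifting $E$ changes only a sign. The space $\operatorname{Hom}(B_pF,FB_p)$ is one-dimensional if $p=wpw^{-1}$ and zero otherwise. This proves the claim.

By Proposition 3 and (R1), $HHH(b)$ is not a torsion module over $\mathbb C[x_c]$. The operators $\rho(g)$ are invertible and semilinear for distinct automorphisms of this ring. By Dedekind's lemma they are linearly independent. Thus $\mathcal T=\rho(\mathbb CS_\mu)$.

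*Conclusion.* Steps 2 and 4 show that $\iota\jmath$ is a multiple of the symmetrizer of $S_\mu$. Steps 1 and 3 show that the multiple is nonzero and that $\iota$ is injective. So $\iota$ is an isomorphism onto the invariants.

The invariants have character $\sum K_{\boldsymbol\lambda\mu}\operatorname{ch}HHH(b)_{\boldsymbol\lambda}$. Comparing with Step 1 and inverting the Kostka matrix gives (5.1). ∎

## 6. Proof of Theorem A

### The Euler characteristic

We have $N=\sum m_\alpha n_\alpha$ and $e(b)=\sum n_\alpha e_\alpha+2\Lambda$. Substituting into (3.2) and (5.1) gives
$$Z^0_L|_{u=1}=\sum_{\boldsymbol\lambda}P_{\boldsymbol\lambda}(L)\prod_\alpha(\omega^{\tau_\alpha}s_{\lambda_\alpha})\big[a^{(1-\tau_\alpha)/2}q^{-1/2}X_\alpha\big],$$
where $\omega s_\lambda=s_{\lambda'}$.

Adjoin odd variables $\zeta_c$ to $CY(b)$, with $d\zeta_c=y_c$. The resulting complex computes $HHH(b)$. Filtering by degree in $\zeta$ gives a finite equivariant spectral sequence
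$$HY(b)\otimes\Lambda[\zeta_c]\Rightarrow HHH(b).$$
Its pages are finitely generated over $\mathbb C[x_c,y_c]$, so their characters are rational functions regular at $u=1$. The differentials have weight $u$, so the value at $u=1$ is the same on every page.

Hence $Z_L=Z^0_L[X/(1-t)]$ at $u=1$. Formula (1.1) follows from $q^{-1/2}/(1-q^{-1})=1/z$ and $\omega s_\lambda=(-1)^{|\lambda|}s_\lambda[-X]$.

### Invariance

By Markov's theorem, with framings recorded, it suffices to treat two moves. One is conjugation of framed braids. The other replaces $\beta\sigma_m^{\pm1}$ by $\beta$ with a twist $\pm1$ on strand $m$.

The cable of a conjugating braid intertwines the two maps from $\prod\mathrm{Br}_{n_\alpha}$. Applying $\rho$ to it gives an equivariant isomorphism. This settles the first move.

For the second, let $b'$ and $b''$ be the two cables, and let $n$ be the size of the last block of $b'$. Let $\Pi$ be partial Hochschild homology in that block, with $y_i=y_i'$ imposed there. It commutes with tensoring by complexes on the other strands, and $HY\circ\Pi=HY$.

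Fact (R2) also holds with $y$. Indeed, homological perturbation gives a shift of $R[y]$ with some differential, and this differential vanishes by parity.

It follows by induction that $\Pi$ turns a crossing of two $n$-blocks into a full twist. In the positive case, view the crossing as the cable of $\sigma_2\sigma_1\sigma_3\sigma_2$ with widths $(n-1,1,n-1,1)$. Closing the last strand removes $\sigma_3$. Rewrite $\sigma_2\sigma_1\sigma_2$ as $\sigma_1\sigma_2\sigma_1$, and apply induction to the middle crossing of two $(n-1)$-blocks. The negative case is the mirror image. So $\Pi F(b')\simeq F(b'')$, with shift $\eta^n$ or $1$. The change of $d_\alpha$ in (3.2) cancels this shift.

A generator acts on $HY(b')$ by $\rho(g)\rho(\gamma)$. Here $g$ is the corresponding generator for $b''$, and $\gamma$ lies on the last block and may be trivial. The rotation defining $\rho(\gamma)$ can be performed inside $\Pi$. Thus $\rho(\gamma)$ is induced by an equivalence $\Pi F(b')\to\Pi F(\gamma b'\gamma^{-1})$. The factor $\rho(g)$ is $\operatorname{tr}(F(g),\Pi\,\mathrm{can})$.

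So on $HY(b'')$ the generator acts as the trace of *some* equivalence $F(g)F(b'')\to F(b'')F(g)$. By Lemma 1, that equivalence is a scalar multiple of $\mathrm{can}$.

The two actions of $S_{\mathbf n}$ therefore differ by a linear character, which is the same for $HY$ and $HHH$. Set $a=q$ in (5.1). For either action, the trivial representation is the only one whose multiplicity space has nonzero Euler characteristic. Hence the character is trivial.

All the isomorphisms used are also linear over $\mathbb C[x_c,y_c]$. ∎

## 7. The symmetry $q\leftrightarrow t$

Call the passage of a strand through a crossing a *pass*. A pass $p$ has edge variables $x_p$ and $x'_p$ before and after it. It has an operator $\xi_p$, the coefficient of that strand's $y$ in the differential of the crossing. Thus $[d,\xi_p]=x_p-x_p'$. The two passes at a crossing have opposite operators, and these factor through $R$. Hence
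$$\sum_p(x_p+x'_p)\xi_p=0.\tag{7.1}$$

Choose a base point on each component $c$, with edge variable $x_c$, and order the passes along $c$ starting there. On $CY(b)$ put
$$\mathsf L=U+2\sum_cx_c\frac{\partial}{\partial y_c},\qquad U=\sum_c\ \sum_{p<p'\text{ on }c}\xi_p\xi_{p'}.$$
This is the operator $F_2$ of Gorsky, Hogancamp and Mellit, written on the closed diagram. It has weight $q/t$. They prove the following [GHM, Theorems 1.10–1.11 and Corollary 1.12].

**(R5)** After an overall grading shift, $\mathsf L^i$ is an isomorphism from the part of $HY(b)$ of $q$-degree $-i$ to the part of $q$-degree $i$, for all $i\ge0$. It extends to an action of $\mathfrak{sl}_2$ compatible with the module structure. Each pair $x_c,y_c$ spans the standard representation.

**Proposition 5.** *The actions of $\mathfrak{sl}_2$ and $S_{\mathbf n}$ on $\mathcal H(L^{\mathbf n})$ commute. The series $Z_L$ is invariant under $q\leftrightarrow t$.*

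*Proof.* We show that $\mathsf L$ commutes, on homology, with rotation and with $\mathrm{can}$.

Let $\xi_c$ be the sum of the $\xi_p$ on $c$. Moving the base point past a pass $p$ changes $\mathsf L$ by
$$2(x_p-x_p')\frac\partial{\partial y_c}+2\xi_p\xi_c=2\Big[\Delta,\ \xi_p\frac\partial{\partial y_c}\Big].$$
So the base points do not matter on homology. Given base points, the formula for $\mathsf L$ depends only on the closed diagram. It therefore commutes with rotation.

For $\mathrm{can}$, put the base points at the left end of the braid. Write $x_{(i)}$ and $x'_{(i)}$ for the variables at the two ends of strand $i$. Set
$$l_i=x_{(i)}+x'_{(i)}+\sum_{j\prec i}(x_{(j)}-x'_{(j)})-\sum_{j\succ i}(x_{(j)}-x'_{(j)}),$$
where $\prec$ is the order in which a component traverses its strands. Telescoping and (7.1) give $[d,U]=\sum l_i\xi_i$. Hence
$$\tilde{\mathsf L}=U+\sum_il_i\,\partial/\partial y_i$$
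commutes with $\Delta$ already on $F(b)$. On Hochschild homology, $l_i=2x_c$ for every strand $i$ of $c$. So $\tilde{\mathsf L}$ induces $\mathsf L$.

The forms $l_i$ depend only on the permutation and the base points. The commutator of $\tilde{\mathsf L}$ with $\mathrm{can}$ is therefore a closed $y$-linear bimodule map of cohomological degree $-2$. It is null-homotopic by Lemma 1.

Thus $\mathsf L$ commutes with $\rho$. The $\mathfrak{sl}_2$ action is determined by $\mathsf L$ and the grading, so it also commutes with $\rho$. By (R5), $q^r\operatorname{Fr}\mathcal H(L^{\mathbf n})$ is invariant under $q\leftrightarrow t$ for some $r$.

By §6, the total character of $\mathcal H(L^{\mathbf n})$ at $u=1$ is a power of $a^{1/2}$ times $\langle b\rangle/z^{|\mathbf n|}$. This is a nonzero Laurent polynomial in $a^{1/2}$ and $z^2$, so it is invariant under $q\mapsto q^{-1}$. Hence $r=0$. ∎

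## 8. Proof of Theorem B

The next result is a variant of the factorization lemmas of [KS, Ok]. We prove the form we need.

**Proposition 6.** *Let $V$ be a factorization system and $Z=\sum_{\mathbf n}\operatorname{Fr}V_{\mathbf n}$. Every Schur coefficient of $(1-q)\operatorname{Log}Z$ lies in $\mathcal L[(1-t^k)^{-1}:k\ge1]$. If all $y_i$ act by zero, it lies in $\mathcal L$.*

*Proof.* Fix the nonempty typed set $I$ whose coefficients we want. We use only subsets of $I$ and bijections between them, so there are finitely many maps and identities to consider.

*Step 1: clear denominators.* For large $k$, multiplying the factorization maps by $\delta_{J,J'}^{2k}$ lets us lift them to maps $V_J\otimes V_{J'}\to V_{J\sqcup J'}$.

Any failure of functoriality or commutativity is killed by a power of $\delta_{J,J'}$. Any failure of associativity is killed by a power of $\delta_{J,J'}\delta_{J,J''}\delta_{J',J''}$. Increasing $k$ multiplies each failure by exactly such a power. So for large $k$, the modules
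$$V_J'=q^{-2k\binom{|J|}2}V_J$$
have weight-preserving products that are functorial, commutative and associative. Each product is invertible after inverting $\delta_{J,J'}$.

*Step 2: restore the character.* We introduce an auxiliary cohomological degree, and count it with signs in characters. For $i\ne j$ in $J$, let
$$Q_{ij}=A_J\ \oplus\ \big[q^{2k}A_J\xrightarrow{(x_i-x_j)^{2k}}A_J\big].$$
The first summand is in degree $0$, and the bracket is in degrees $0$ and $1$. Define
$$U_J=V'_J\otimes_{A_J}\bigotimes_{\{i,j\}\subset J}Q_{ij}.$$

The character does not depend on the differential. Replace the differential of each $Q_{ij}$ by the identity map between its two unshifted copies of $A_J$. The homology of $U_J$ then becomes $V_J$, equivariantly. So $\operatorname{Fr}U_J=\operatorname{Fr}V_J$.

For $i\in J$ and $j\in J'$, include the first summand in $Q_{ij}$. Together with Step 1, this gives functorial, commutative and associative products $U_J\otimes U_{J'}\to U_{J\sqcup J'}$. The bracket in $Q_{ij}$ is contractible once $x_i-x_j$ is inverted. So these products are quasi-isomorphisms after inverting $\delta_{J,J'}$.

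*Step 3: a complex computing the logarithm.* Order the set partitions of $I$ by coarsening, with extreme elements $\hat0$ and $\hat1$. The products make $U_\pi=\bigotimes_{J\in\pi}U_J$ a functor on this lattice. Put
$$\mathcal G=\bigoplus_{r\ge0}\ \bigoplus_{\pi_0<\dots<\pi_r=\hat1}U_{\pi_0}[r].$$
Its differential is the internal one plus the alternating sum of the maps omitting $\pi_i$, for $i<r$. Omitting $\pi_0$ uses the product. This is an equivariant bounded complex of finitely generated $A_I$-modules.

We claim that $\operatorname{Fr}\mathcal G$ is the part of $\operatorname{Log}Z$ in the degree of $I$. For a symmetric function $f$, put
$$\partial f=f[h_1+h_2+\cdots]-f,\qquad\Omega=\sum_r(-1)^r\partial^rp_1 .$$
Telescoping gives $\Omega[h_1+h_2+\cdots]=p_1$, so $\operatorname{Log}Z=\Omega[Z-1]$.

Plethysm corresponds to summing over set partitions. By induction, $\partial^rp_1$ is the Frobenius series of the chains $\hat0=\pi_0<\dots<\pi_r=\hat1$. So $(\partial^rp_1)[Z-1]$ gives the character of $\bigoplus_{\pi_0<\dots<\pi_r=\hat1}U_{\pi_0}$. This proves the claim.

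*Step 4: its support.* Let $\mathfrak p$ be a prime of $A_I$. Let $\kappa$ be the partition of $I$ defined by the relation $x_i-x_j\in\mathfrak p$, and suppose $\kappa\ne\hat1$. We show that $\mathcal G_{\mathfrak p}$ is acyclic.

By Step 2, the natural map $U_{\pi\wedge\kappa}\to U_\pi$ is a quasi-isomorphism at $\mathfrak p$. So we may replace each $U_{\pi_0}$ in $\mathcal G$ by $U_{\pi_0\wedge\kappa}$. Filter the result by $\nu=\pi_0\wedge\kappa$. The graded pieces are $U_\nu\otimes C_\nu$, where $C_\nu$ is spanned by the chains with $\pi_0\wedge\kappa=\nu$.

For $\nu\le\kappa$, the chains with $\pi_0\ge\nu$ form the augmented chain complex of the poset $[\nu,\hat1)$. This poset has a minimum, so the complex is acyclic. It is filtered by the $C_{\nu'}$ with $\nu\le\nu'\le\kappa$. Descending induction on $\nu$ shows that every $C_\nu$ is acyclic, as required.

*Step 5: denominators.* By Step 4, a power of the ideal generated by all $x_i-x_j$ kills $H(\mathcal G)$. So each multiplicity space of $H(\mathcal G)$ is finitely generated over
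$$\mathbb C\Big[\sum x_i\Big]\otimes\mathbb C[y_i:i\in I]^{\operatorname{Aut}I}.$$
This is a polynomial ring with one generator of weight $q$ and the others of weights $t^k$. The first assertion follows from the form of its Hilbert series. If the $y_i$ act by zero, the second tensor factor can be omitted. ∎

**Proof of Theorem B.** Apply Proposition 6 to the systems of Proposition 3. The remaining shift in (3.2) is the substitution $X_\alpha\mapsto\eta^{-d_\alpha}X_\alpha$, which commutes with $\operatorname{Log}$. This proves the assertion about $Z^0_L$.

Let $f$ be a Schur coefficient of $M\operatorname{Log}Z_L$. By Proposition 6, its denominator is a product of factors $1-t^k$. The involution $q\leftrightarrow t$ commutes with $\operatorname{Log}$, so $f$ is invariant by Proposition 5. Thus $f$ can also be written with denominator a product of factors $1-q^k$. These two kinds of denominator are coprime in the unique factorization domain $\mathcal L$. Hence $f\in\mathcal L$.

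The ring of invariants of the involution on $\mathcal L$ is $\mathbb Z[a^{\pm1},u^{\pm1}][q+t]$. Since $q+t=1+u^2-M$, the element $f$ is a polynomial in $M$ over $\mathbb Z[a^{\pm1},u^{\pm1}]$. Its coefficients are the integers $\mathsf N_{\boldsymbol\lambda,g,i,j}$. ∎

## 9. Proof of Theorem C

Let $n=|\lambda|$ and $A=\mathbb C[x_1,y_1,\dots,x_n,y_n]$. We use Haiman's theorem [Ha]. The irreducible variety $\operatorname{Hilb}^n(\mathbb C^2)$ carries a vector bundle of $S_n$-equivariant quotients of $A$, called the Procesi bundle. At a reduced subscheme its fiber is the coordinate ring of the corresponding free orbit. At the monomial ideal of $\lambda$ its fiber is the Garsia–Haiman module $R_\lambda$, whose Frobenius character is the modified Macdonald polynomial $\tilde H_\lambda(X;q,t)$. Exchanging $x$ and $y$ carries $R_\lambda$ to $R_{\lambda'}$.

Define
$$\mathbf H_\lambda(K)=\operatorname{Tor}^A_*\big(R_\lambda,\mathcal H(K^n)\big)^{S_n}.$$
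The fourth grading is the Tor degree. This space is finite-dimensional, and it is a knot invariant by §6.

Choose a finite equivariant graded free resolution $\mathcal F_\bullet$ of $\mathcal H(K^n)$. For any representation $V$ we have $\operatorname{Fr}(A\otimes V)=(\operatorname{Fr}V)[X/M]$. Hence, with the Hall inner product,
$$\mathcal P_\lambda=\big\langle Z_K[MX],\tilde H_\lambda\big\rangle.\tag{9.1}$$

**(1)** By (1.1), at $u=1$ we have
$$Z_K[MX]=\sum_\mu(a/q)^{|\mu|/2}P_\mu(K)\,s_\mu[(1-q)X].$$
The polynomial $\tilde H_\lambda(X;q,q^{-1})$ is proportional to $s_\lambda[X/(1-q)]$. So $\mathcal P_\lambda|_{u=1}$ is $P_\lambda(K)$ times a factor independent of $K$. For the unknot, $Z[MX]=\operatorname{Exp}((1-a)X)$. Then (9.1) gives $\tilde H_\lambda[1-a]$, which equals $\prod(1-aq^{c(\square)})$ at $t=q^{-1}$. This determines the factor.

**(2)** Give $q$, $t$ and $u$ degree one. The $\mathfrak{sl}_2$ action preserves this degree, and each graded piece of $\mathcal H(K^n)$ is finite-dimensional. So the action integrates to $SL_2$. By Proposition 5 the Weyl element commutes with $S_n$. It exchanges $q$ with $t$, and it exchanges $x_i$ with $y_i$ up to scalars independent of $i$. It therefore induces the required isomorphism on Tor.

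**(3)** Tensor $\mathcal F_\bullet$ over $A$ with the Procesi bundle and take $S_n$-invariants. This gives a bounded complex of vector bundles whose fiber at $\lambda$ has homology $\mathbf H_\lambda(K)$.

By (R1), $\mathcal H(K)$ is free of rank $r=\dim\mathbf H_\square(K)$. By Proposition 3, $\mathcal H(K^n)$ is free of rank $r^n$ where the $x_i$ are distinct. So the homology of the generic fiber has dimension $r^n$. Upper semicontinuity gives the inequality.

**(4)** By Theorem B, $Z_K=\operatorname{Exp}(\mathcal B/M)$, where $\mathcal B$ has Schur coefficients in $\mathcal L$. The expression $p_\mu[MX]/M$ is regular at $q=1$, and it vanishes there unless $\mu$ has one part. The same holds after applying any $\psi_d$.

So $Z_K[MX]|_{q=1}$ is the exponential of a linear combination of the power sums $p_k$. Pairing with such a series is a ring homomorphism. The assertion now follows from (9.1) and the standard identity $\tilde H_\lambda(X;1,t)=\prod_j\tilde H_{(1^{\lambda'_j})}(X;1,t)$. ∎

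## References

- [Co] L. Conners, *Row-column mirror symmetry for colored torus knot homology*, arXiv:2303.16271.
- [ES] T. Ekholm, V. Shende, *Colored HOMFLYPT counts holomorphic curves*, arXiv:2101.00619.
- [EW] B. Elias, G. Williamson, *The Hodge theory of Soergel bimodules*, Ann. of Math. 180 (2014).
- [GGS] E. Gorsky, S. Gukov, M. Stošić, *Quadruply-graded colored homology of knots*, arXiv:1304.3481.
- [GH] E. Gorsky, M. Hogancamp, *Hilbert schemes and y-ification of Khovanov–Rozansky homology*, arXiv:1712.03938.
- [GHM] E. Gorsky, M. Hogancamp, A. Mellit, *Tautological classes and symmetry in Khovanov–Rozansky homology*, arXiv:2103.01212.
- [GKS] S. Garoufalidis, P. Kucharski, P. Sułkowski, *Knots, BPS states, and algebraic curves*, arXiv:1504.06327.
- [GNR] E. Gorsky, A. Neguț, J. Rasmussen, *Flag Hilbert schemes, colored projectors and Khovanov–Rozansky homology*, arXiv:1608.07308.
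- [GS] S. Gukov, M. Stošić, *Homological algebra of knots and BPS states*, arXiv:1112.0030.
- [GSV] S. Gukov, A. Schwarz, C. Vafa, *Khovanov–Rozansky homology and topological strings*, Lett. Math. Phys. 74 (2005).
- [GW] E. Gorsky, P. Wedrich, *Evaluations of annular Khovanov–Rozansky homology*, arXiv:1904.04481.
- [Ha] M. Haiman, *Hilbert schemes, polygraphs and the Macdonald positivity conjecture*, J. Amer. Math. Soc. 14 (2001).
- [Ho] M. Hogancamp, *Categorified Young symmetrizers and stable homology of torus links*, arXiv:1505.08148.
- [HRW] M. Hogancamp, D. Rose, P. Wedrich, *A skein relation for singular Soergel bimodules*, arXiv:2107.08117.
- [Kh] M. Khovanov, *Triply-graded link homology and Hochschild homology of Soergel bimodules*, Internat. J. Math. 18 (2007).
- [KN] M. Kameyama, S. Nawata, *Refined large N duality for knots*, arXiv:1703.05408.
- [KRSS] P. Kucharski, M. Reineke, M. Stošić, P. Sułkowski, *Knots-quivers correspondence*, arXiv:1707.04017.
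- [KS] M. Kontsevich, Y. Soibelman, *Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson–Thomas invariants*, arXiv:1006.2706.
- [LMV] J. Labastida, M. Mariño, C. Vafa, *Knots, links and branes at large N*, JHEP 11 (2000) 007.
- [LP] K. Liu, P. Peng, *Proof of the Labastida–Mariño–Ooguri–Vafa conjecture*, J. Differential Geom. 85 (2010).
- [LPZ] K. Liu, P. Peng, S. Zhu, *A proof of the framed LMOV conjecture for links*, arXiv:2610.18618.
- [Lu] S. Lukac, *Idempotents of the Hecke algebra become Schur functions in the skein of the annulus*, Math. Proc. Cambridge Philos. Soc. 138 (2005).
- [Ok] A. Okounkov, *Lectures on K-theoretic computations in enumerative geometry*, arXiv:1512.07363.
- [OV] H. Ooguri, C. Vafa, *Knot invariants and topological strings*, Nucl. Phys. B 577 (2000).
- [PS] K. Ponto, M. Shulman, *Shadows and traces in bicategories*, J. Homotopy Relat. Struct. 8 (2013).
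- [We] P. Wedrich, *Exponential growth of colored HOMFLY-PT homology*, Adv. Math. 353 (2019).
- [WW] B. Webster, G. Williamson, *A geometric construction of colored HOMFLYPT homology*, Geom. Topol. 21 (2017).
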